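# Optimal maximal inequalities for Cantor measures of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<\alpha<1$ we construct a measure on the line, with support of dimension $\alpha$, whose maximal operator over all dilations is bounded on $L^p$ exactly when $p\ge1/\alpha$. Its single-scale maximal operator satisfies every $L^p\to L^q$ estimate that is possible in dimension $\alpha$, including the endpoints. This answers a question of Łaba and Pramanik. We also show that for Ahlfors regular fractal percolation the exact $L^p$ range is $p>1/\alpha$.

## 1. Introduction

For a probability measure $\mu$ on $[1,2]$, put
$$A_tf(x)=\int f(x+tu)\,d\mu(u),\qquad Mf=\sup_{1\le t\le2}|A_tf|,\qquad \mathcal Mf=\sup_{t>0}|A_tf|.$$
These are one-dimensional analogues of the spherical maximal operators. If $\operatorname{supp}\mu$ has Hausdorff dimension $\alpha$ and $M:L^p\to L^q$ is bounded, then simple examples (§7.3) force $(1/p,1/q)$ to lie in the closed triangle
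$$\Delta(\alpha)=\{(x,y):\ 0\le x\le\alpha,\ \ (1-\alpha)x\le y\le x\}.$$
Łaba and Pramanik [6, §1.2, Remark 3] raised the question of which dimensions and exponents can actually occur. It is restated in [9].

### Previous results

- Łaba and Pramanik [6] constructed, for $\alpha>2/3$, measures for which $\mathcal M$ is bounded on $L^p$ when $p>(2-\alpha)/\alpha$. For these $p$, $M$ maps $L^p$ to $L^q$ when $p\le q<p\alpha/(2-2\alpha)$.
- Shmerkin and Suomala [9] treated Ahlfors regular fractal percolation with $\alpha>1/2$. They obtained $p>p_0(\alpha)$ and $p\le q\le p/(p_0-1)$. Their threshold $p_0$ equals $1/\alpha$ only for $\alpha=3/4,5/6,7/8,\dots$. An earlier announcement of theirs, reported in [5], gives $p>1/\alpha$ for $\alpha=1-1/k$, $k\ge2$.
- Łaba [5] used decoupling to reach arbitrarily small dimensions, with $p$ close to $2/\alpha$, but with a loss of derivatives.

To my knowledge, no bound on any $L^p$ with $p<\infty$ was known for $\alpha<1/2$. Neither the endpoint $p=1/\alpha$ nor the optimal range of $q$ was known for any $\alpha<1$.

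### New results

**Theorem 1.** *For every $0<\alpha<1$ there is a probability measure $\mu$ on $[1,2]$, whose support has Hausdorff and box dimension $\alpha$, such that:*

1. *$\mathcal M$ is bounded on $L^p(\mathbb R)$ if and only if $p\ge1/\alpha$;*
2. *$M:L^p(\mathbb R)\to L^q(\mathbb R)$ is bounded if and only if $(1/p,1/q)\in\Delta(\alpha)$.*

*No probability measure on $[1,2]$ with support of Hausdorff dimension $\alpha$ has a larger range in either statement.*

**Theorem 2.** *Let $0<\alpha<1$, and let $\mu$ be the Ahlfors $\alpha$-regular fractal percolation measure of [9] (the case $\kappa=0$ in §2). Almost surely, $\mathcal M$ is bounded on $L^p$ if and only if $p>1/\alpha$, and $M:L^p\to L^q$ is bounded whenever $p>1/\alpha$ and $p\le q<p/(1-\alpha)$.*

For the measure in Theorem 2, the only case we leave undecided is $q=p/(1-\alpha)$ with $1/\alpha<p<\infty$.

It suffices to prove the bounds for Schwartz functions. Monotone convergence extends them to nonnegative lower semicontinuous functions, and majorization extends them to Borel functions.

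The usual consequences now hold in every dimension. First, $A_tf\to f$ almost everywhere as $t\to0$, for all $f\in L^p_{\rm loc}$ with $p$ in the stated range. Second, if a Borel set $F$ contains a copy $x+t(x)\operatorname{supp}\mu$, $t(x)>0$, for every $x$ in a Borel set $X$, then $|F|\ge c|X|$.

### Method

We use the construction of Chen [3]. It is a random binary tree that branches either once or twice at each level, so the number of intervals can be prescribed up to a constant factor. Chen's key idea is to branch slightly in excess of dimension $\alpha$. This leaves the dimension unchanged but pays for the losses in a probabilistic estimate. He used a logarithmic excess to reach endpoint Fourier decay. We use an excess of $2^{n^{3/4}}$ at level $n$.

For this to work we need the critical maximal estimate with a much smaller loss. We prove it with loss $2^{O(\sqrt n\log n)}$, using two ingredients.

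The first is that any one local piece of $f$ can have a large average over only a few of the independent subtrees. The second is a weighted decoupling inequality, in the spirit of refined decoupling [4], that controls those few subtrees. As in [2, 5], the decoupling is carried out in thin frequency bands.

The proofs use only standard tools of harmonic analysis and probability.

## 2. The measures

Fix $\alpha\in(0,1)$ and $\kappa\in\{0,1\}$. Choose integers $T_n$ with $T_0=1$, $T_n/T_{n-1}\in\{1,2\}$ and
$$T_n\approx2^{\alpha n+\kappa n^{3/4}}.$$
This is possible because the increments of the exponent eventually lie in $(0,1)$.

Let $\mathcal T_0=\{[1,2)\}$. To form $\mathcal T_n$, bisect every interval of $\mathcal T_{n-1}$. If $T_n=2T_{n-1}$, keep both halves. Otherwise keep one half, chosen uniformly and independently of all other choices.

Let $\mu$ be the probability measure that gives mass $1/T_n$ to each $\theta\in\mathcal T_n$. It satisfies $\mu(I)\lesssim|I|^\alpha$, and $T_n=2^{\alpha n+o(n)}$. Hence its support has Hausdorff and box dimension $\alpha$. For $\kappa=0$ it is Ahlfors regular, and this is the model of [9]. We show that $\kappa=1$ gives Theorem 1 almost surely.

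For $\theta\in\mathcal T_m$, let $u_\theta$ be its left endpoint and let $\mu_\theta=T_m\,\mu|_\theta$. Let $\nu^\theta$ be the image of $\mu_\theta$ under $u\mapsto2^m(u-u_\theta)$. Given $\mathcal T_m$, the measures $\nu^\theta$ on $[0,1]$ are independent and identically distributed.

**Parameters.** Fix an even integer $d\ge6/\alpha$. For a large integer $n$, which will index the frequency $2^n$, put
$$b=\lceil\sqrt n\,\rceil,\qquad B=2^b,\qquad \beta=\alpha+\tfrac\kappa2n^{-1/4},\qquad r=\frac1\beta,\qquad \bar r=r+1+\frac1{r-1}.$$
Thus $(1/r,1/\bar r)=(\beta,\beta(1-\beta))$ is a vertex of $\Delta(\beta)$. We take $n$ large enough that $\beta\le(1+\alpha)/2$. By the mean value theorem,
$$\frac{T_{m+i}}{T_m}\gtrsim2^{\alpha i}\ \text{ for all }m,i\ge0,\qquad \frac{T_{m+i}}{T_m}\gtrsim2^{\beta i}\ \text{ if }m+i\le n.\tag{1}$$
Let $\delta=\alpha/(4d+12)$. Let $m_*$ be the largest multiple of $b$ not exceeding $(1-\delta)n$, and put $R=2^{n-m_*}$. Then $2^{\delta n}\le R\le B2^{\delta n}$.

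**Notation.** Constants never depend on $n$. We write
$$X\lessapprox Y\quad\text{if}\quad X\le2^{C\sqrt n\log n}\,Y.$$
In particular $B^C\lessapprox1$ and $(n^C)^{n/b}\lessapprox1$. We write $e(x)=e^{2\pi ix}$, $\nu(h)=\int h\,d\nu$, and $\langle h\rangle_I$ for the Lebesgue average of $h$ on $I$. The symbol $\operatorname{avg}$ denotes an average over a finite set. The *spectrum* of a function is the support of its Fourier transform.

Fix smooth functions $\eta$ and $\gamma$ as follows. The function $\eta$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $\gamma$ is supported in $[-1,1]$ and satisfies $\sum_{j\in\mathbb Z}\gamma(\cdot-j)=1$. Let $P_n$ be the operator with Fourier multiplier $\eta(2^{-n}\xi)-\eta(2^{1-n}\xi)$.

## 3. Three almost sure properties

For $\theta\in\mathcal T_m$, define $S_\theta\subset\{0,\dots,B-1\}$ so that the intervals of $\mathcal T_{m+b}$ inside $\theta$ have left endpoints $u_\theta+2^{-m-b}s$, $s\in S_\theta$. A *step function* will mean a function on $[0,1)$ that is constant on the dyadic intervals of length $1/B$.

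**Proposition 3.** *Almost surely, the following hold for all sufficiently large $n$.*

**(A)** *If $m+b\le n$ and $h\ge0$ is a step function with $\|h\|_r\le1$, then $\nu^\theta(h)\le n^2$ for all but at most $B^2$ intervals $\theta\in\mathcal T_m$.*

**(B)** *If $m+b\le n$, $\theta\in\mathcal T_m$ and $p\ge r$, then for all complex numbers $c_s$,*
$$\int_0^1\Big|\operatorname*{avg}_{s\in S_\theta}c_se(sv)\Big|^{2p}dv\le n^CB^{-1}\Big(\operatorname*{avg}_{s\in S_\theta}|c_s|^2\Big)^p.$$

**(C)** *If $f\in L^d(\mathbb R)$ has spectrum in $\{R/4\le|\xi|\le8R\}$, then*
$$\operatorname*{avg}_{\theta\in\mathcal T_{m_*}}\Big\|\int f(\cdot+u)\,d\nu^\theta(u)\Big\|_d^d\lesssim R^{-2}\|f\|_d^d.$$

We show that each property fails with probability summable in $n$. The Borel–Cantelli lemma then gives the proposition.

Fix $\theta\in\mathcal T_m$, and write $\nu=\nu^\theta$ and $T'_i=T_{m+i}/T_m$. Let $\nu_i$ be normalized Lebesgue measure on the $T'_i$ intervals that survive to level $i$ in the construction of $\nu$. For any integrable $h$, the difference $\nu_{i+1}(h)-\nu_i(h)$ is zero at a branching level. At any other level it equals
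$$\sum_I\epsilon_ID_I,\qquad D_I=\frac{\langle h\rangle_{I^+}-\langle h\rangle_{I^-}}{2T'_i}.\tag{2}$$
Here $I$ runs over the surviving intervals of level $i$, $I^\pm$ are its halves, and the $\epsilon_I$ are independent random signs.

**Lemma 4.** *Let $h\ge0$ be a step function, let $0\le i_0\le b$, and let $A,H>0$ be constants. Suppose that $\nu_{i_0}(h)\le A$ always. Suppose also that $\langle h\rangle_I\le HT'_i$ for every dyadic interval $I$ of length $2^{-i}$ with $i_0\le i\le b$. Then for $v>0$,*
$$\mathbb P\big(\nu(h)>2A+2bHv\big)\le e^{-v}.$$

*Proof.* Since $|D_I|\le\langle h\rangle_I/T'_i\le H$, we have $\sum_ID_I^2\le H\nu_i(h)$. Using $\cosh x\le e^{x^2/2}$, we get
$$\mathbb E\big[e^{\lambda\nu_{i+1}(h)}\mid\nu_i\big]\le e^{(\lambda+\lambda^2H/2)\nu_i(h)}.$$
The numbers $\lambda_i=1/(H(b+i))$ satisfy $\lambda_{i+1}+\lambda_{i+1}^2H/2\le\lambda_i$. So $e^{\lambda_i\nu_i(h)}$, $i_0\le i\le b$, is a supermartingale. As $\nu(h)=\nu_b(h)$, this gives $\mathbb E\,e^{\nu(h)/(2bH)}\le e^{A/(bH)}$. Apply Markov's inequality. ∎

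### Proof of (A)

The step function $\lceil h\rceil$ takes values in $\{0,\dots,B\}$ and has $L^r$ norm at most $2$. There are at most $(B+1)^B\le2^{B^2}$ such functions. Fix one of them.

By Hölder's inequality and (1), its average on a dyadic interval of length $2^{-i}$, $i\le b$, is at most $2\cdot2^{\beta i}\lesssim T'_i$. Apply Lemma 4 with $i_0=0$, $A=2$, $H\approx1$ and $v=3n$. For large $n$ this gives
$$\mathbb P\big(\nu^\theta(\lceil h\rceil)>n^2\big)\le e^{-3n}.$$
By independence, the probability that this happens for at least $B^2$ intervals $\theta\in\mathcal T_m$ is at most $(2^ne^{-3n})^{B^2}$. Summing over $m$ and over the functions bounds the failure probability by $n(2^{n+1}e^{-3n})^{B^2}$. ∎

### Proof of (B)

This is a version of Bourgain's $\Lambda(p)$ theorem [1] for our random trees, with a logarithmic loss. We use Maurey's sampling argument, as in [8].

Call a function $g$ on $\mathbb Z/B\mathbb Z$ an *$N$-average* if
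$$g(s)=\frac1N\sum_{k\in\Omega}\omega_ke(sk/B),\qquad\Omega\subset\mathbb Z/B\mathbb Z,\quad|\Omega|=N,\quad\omega_k\in\{\pm1,\pm i\}.$$
We claim that, outside an event of summable probability,
$$\operatorname*{avg}_{s\in S_\theta}|g(s)|^2\lesssim n^3N^{-\beta}\tag{3}$$
for all the relevant $\theta$, all $1\le N\le B$ and all $N$-averages $g$.

Let $\lambda\in\{1,\frac12,\dots,\frac1B\}$ and $\ell=\lceil C_0n\lambda^{-2}\rceil$, where $C_0$ is a large constant. Let $\mathcal G_\lambda$ be the set of all averages of $\ell$ functions of the form $\omega e(sk/B)$, with $\omega\in\{\pm1,\pm i\}$ and repetitions allowed. Then $\log|\mathcal G_\lambda|\lesssim nb\lambda^{-2}$.

Sample $\ell$ terms of an $N$-average $g$ independently. Hoeffding's inequality and a union bound over $s$ show that some $g'\in\mathcal G_\lambda$ satisfies $\|g-g'\|_\infty\le\lambda/4$. The set $V=\{|g'|>\lambda/2\}$ contains $\{|g|>\lambda\}$ and is contained in $\{|g|>\lambda/4\}$. By Parseval's identity,
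$$|V|/B\le16/(N\lambda^2).\tag{4}$$

Now fix $\theta,N,\lambda$ and any $g'\in\mathcal G_\lambda$ whose set $V$ satisfies (4). Apply Lemma 4 to the indicator of $\bigcup_{s\in V}[s/B,(s+1)/B)$, with
$$i_0=\lfloor\log_2N\rfloor,\qquad H=\frac1{T'_{i_0}}\lesssim N^{-\beta},\qquad A=\frac{2^{i_0}}{T'_{i_0}}\cdot\frac{16}{N\lambda^2}\lesssim N^{-\beta}\lambda^{-2},$$
and $v=\log|\mathcal G_\lambda|+3n$. We obtain
$$|S_\theta\cap V|/|S_\theta|\lesssim n^2N^{-\beta}\lambda^{-2}.$$
This holds for all the choices simultaneously, except with probability at most $2^{n+1}B(b+1)e^{-3n}$. Since $|g|^2\le B^{-2}+\sum_\lambda4\lambda^2\mathbf 1_{\{|g|>\lambda\}}$, the claim (3) follows.

Normalize $\operatorname{avg}|c_s|^2=1$ and put $\Phi(k)=\operatorname{avg}_{s\in S_\theta}c_se(sk/B)$. Let $\Omega$ index the $N$ largest values of $|\Phi|$. Choose $\omega_k$ with $\operatorname{Re}(\omega_k\Phi(k))\ge|\Phi(k)|/2$, and let $g$ be the resulting $N$-average. By Cauchy–Schwarz and (3), the $N$-th largest value of $|\Phi|$ is at most
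$$2\Big|\operatorname*{avg}_{s\in S_\theta}c_sg(s)\Big|\lesssim n^{3/2}N^{-\beta/2}.$$
Hence $\sum_k|\Phi(k)|^{2r}\le n^C$. Since $|\Phi|\le1$, the same bound holds with any exponent $2p\ge2r$. Apply it to the coefficients $c_se(sv/B)$ and integrate over $v\in[0,1]$ to obtain (B). ∎

### Proof of (C)

We may assume that $f$ is real. We first bound the expectation for a fixed $f$.

Let $F$ be the antiderivative of $f$ that has the same spectrum, so that $\|F\|_d\lesssim R^{-1}\|f\|_d$. Put $Z(x)=\sup_{[x,x+1]}(|f|+R|F|)$. We have
$$\sup_{[x,x+1]}|f|^d\le\int_x^{x+1}\big(|f|^d+d\,|f|^{d-1}|f'|\big),$$
and similarly for $F$. Bernstein's inequality therefore gives $\int Z^d\lesssim R\|f\|_d^d$.

For $h=f(x+\cdot)$ and a dyadic interval $I\subset[0,1]$ of length $2^{-i}$, we have $|\langle h\rangle_I|\le2Z(x)\min(1,2^i/R)$. In particular $|\nu_0(h)|\le2Z(x)/R$. Reveal the signs in (2) one at a time. The resulting martingale converges to $\nu(h)$. Its differences have deterministic bounds whose squares sum to
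$$\lesssim Z(x)^2\sum_{i\ge0}2^{-\alpha i}\min(1,2^i/R)^2\lesssim R^{-\alpha}Z(x)^2.$$
Azuma's inequality gives $\mathbb E|\nu(h)|^d\lesssim R^{-\alpha d/2}Z(x)^d\le R^{-3}Z(x)^d$. Therefore
$$\mathbb E\Big\|\int f(\cdot+u)\,d\nu(u)\Big\|_d^d\lesssim R^{-2}\|f\|_d^d.\tag{5}$$

Next we compare the average over $\theta$ with the expectation, uniformly in $f$. Take a real even Schwartz function $\psi$ with $\hat\psi=1$ on $\{1/4\le|\xi|\le8\}$, and put $K_\nu(y)=\int R\psi(R(y-u))\,d\nu(u)$. Then
$$\int f(x+u)\,d\nu(u)=\int f(x+y)K_\nu(y)\,dy,\qquad|K_\nu(y)|\lesssim R(1+|y|)^{-2}.$$
On $\mathbb R^d$ define
$$\mathcal D(y)=\operatorname*{avg}_{\theta\in\mathcal T_{m_*}}\prod_{j=1}^dK_{\nu^\theta}(y_j)-\mathbb E\prod_{j=1}^dK_\nu(y_j).$$
Expand the $d$-th powers and use Hölder's inequality in $x$. The left sides of (C) and (5) then differ by at most $\|\mathcal D\|_1\|f\|_d^d$.

By independence, $\mathbb E|\mathcal D(y)|\lesssim T_{m_*}^{-1/2}R^d\prod_j(1+|y_j|)^{-2}$. Hence
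$$\mathbb P\big(\|\mathcal D\|_1>R^{-2}\big)\lesssim T_{m_*}^{-1/2}R^{d+2}\le2^{-\alpha n/4+O(\sqrt n)},$$
which is summable. ∎

From now on we fix a realization for which Proposition 3 holds, and we take $n$ large. The rest of the argument is deterministic.

## 4. A weighted decoupling inequality

Let $m\le n$ be a multiple of $b$, and let $|\xi_0|\ge2^m$. Put
$$\sigma=|\xi_0|/B,\qquad\rho(t)=\big(1+2^{-m}|\xi_0|\operatorname{dist}(t,[1,2])\big)^{-2}.$$
For each $\theta\in\mathcal T_m$, let $h_\theta$ and $w_\theta$ be bounded continuous functions on $\mathbb R$ such that:

- $h_\theta$ has spectrum in $[\xi_0-\sigma,\xi_0+\sigma]$;
- $w_\theta>0$, and $w_\theta(y+z)\le(1+\sigma|z|)^2w_\theta(y)$ for all $y,z$.

We also allow $h_\theta\equiv w_\theta\equiv0$, with the convention $0/0=0$.

Let $\theta(u)$ be the interval of $\mathcal T_m$ containing $u$. For $\tau\in\mathcal T_l$ with $l\le m$, define
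$$H_\tau(x,t)=\int h_{\theta(u)}(x+tu)\,d\mu_\tau(u),\qquad W_\tau(x,t)=\int w_{\theta(u)}(x+tu)\,d\mu_\tau(u).$$
We omit the subscript when $\tau=[1,2)$.

**Proposition 5.** *For $r\le p\le d/2$,*
$$\iint_{\mathbb R^2}\frac{|H|^{2p}}{W^{p-1}}\,\rho(t)\,dx\,dt\ \lessapprox\ 2^{-m}\operatorname*{avg}_{\theta\in\mathcal T_m}\iint_{\mathbb R^2}\frac{|H_\theta|^{2p}}{W_\theta^{p-1}}\,\rho(t)\,dx\,dt.$$

*Proof.* Let $\tau\in\mathcal T_l$ with $l+b\le m$. For $s\in S_\tau$, write $H_s,W_s$ for the functions attached to the corresponding interval of $\mathcal T_{l+b}$. Then $H_\tau=\operatorname{avg}_sH_s$ and $W_\tau=\operatorname{avg}_sW_s$. It suffices to prove
$$\iint\frac{|H_\tau|^{2p}}{W_\tau^{p-1}}\,\rho\ \lesssim\ n^CB^{-1}\operatorname*{avg}_s\iint\frac{|H_s|^{2p}}{W_s^{p-1}}\,\rho,\tag{6}$$
and to iterate this $m/b$ times. We may assume $W_\tau>0$.

Put $\Lambda=2^{-l-b}\xi_0$. Fix $z\in\mathbb R$, and restrict all functions to the line
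$$t=v/\Lambda,\qquad x=z-tu_\tau\qquad(v\in\mathbb R).$$
On this line, $x+tu=z+v(u-u_\tau)/\Lambda$. The frequencies of $H_s$ in the variable $v$ therefore have the form $(\xi/\xi_0)(s+s')$, where $|\xi/\xi_0-1|\le1/B$ and $0\le s'\le1$. These lie in $[s-1,s+2]$.

Thus $H_s(v)=e(sv)G_s(v)$, where $G_s$ is bounded and has spectrum in $[-2,2]$. Fix a Schwartz function $\zeta$ with $\hat\zeta=1$ on $[-3,3]$. Then
$$H_\tau(v)=\int\zeta(v-y)\operatorname*{avg}_s\big[G_s(y)e(sv)\big]\,dy.$$

Changing $v$ by $y$ changes $x+tu$ by at most $|y|/\sigma$ for $u\in\tau$. It changes $t$ by at most $2^m|y|/|\xi_0|$. Hence the weight $\omega=W_\tau^{1-p}\rho$ satisfies $\omega(v)\le(1+|v-y|)^{2p}\omega(y)$. By Hölder's inequality and the decay of $\zeta$,
$$|H_\tau(v)|^{2p}\omega(v)\lesssim\int(1+|v-y|)^{-2}\Big|\operatorname*{avg}_sG_s(y)e(sv)\Big|^{2p}\omega(y)\,dy.$$
Integrate in $v$, applying (B) on each unit interval with $y$ fixed. This gives
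$$\int|H_\tau|^{2p}\omega\lesssim n^CB^{-1}\int\Big(\operatorname*{avg}_s|H_s|^2\Big)^p\omega.$$
By Hölder's inequality in $s$,
$$\Big(\operatorname*{avg}_s|H_s|^2\Big)^p\le W_\tau^{p-1}\operatorname*{avg}_s\frac{|H_s|^{2p}}{W_s^{p-1}}.$$
Insert this and integrate in $z$ to obtain (6). ∎

## 5. The critical estimate, with a small loss

Let $\phi_m(y)=2^{m-1}(1+2^m|y|)^{-2}$. This kernel has integral $1$, and
$$\phi_m(y+z)\le(1+2^m|z|)^2\phi_m(y),\qquad\phi_l*\phi_m\lesssim\phi_l\quad(l\le m).$$
For $f\in L^r$ put $f_m=(|f|^r*\phi_m)^{1/r}$. Then $\|f_m\|_r=\|f\|_r$ and $\|f_m\|_\infty\le2^{m/r}\|f\|_r$. Moreover
$$f_m(y)\approx f_m(y')\quad\text{if }|y-y'|\lesssim2^{-m},\tag{7}$$
and by Jensen's inequality
$$(f_m*\phi_l)^r\le f_m^r*\phi_l\lesssim f_l^r\quad\text{if }l\le m.\tag{8}$$

**Proposition 6.** *For every unit interval $I$, we have $\|Mf_n\|_{L^{\bar r}(I)}\lessapprox\|f\|_r$.*

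*Proof.* Normalize $\|f\|_r=1$ and put $N_m=\|Mf_m\|_{L^{\bar r}(I)}$. We shall prove that, for every positive multiple $m$ of $b$ with $m+b\le n$,
$$N_{m+b}\lesssim n^2N_m+nN_{m-b}+2^{C\sqrt n\log n}.\tag{9}$$
Since $N_0,N_b\le B$, iterating at most $\sqrt n$ times gives $N_m\lessapprox1$ for the largest multiple $m\le n$ of $b$. For that $m$ we have $\phi_n\le B\phi_m$, so the proposition follows.

**Step 1: removing the typical subtrees.** Let $J\subset\mathbb R$ be a dyadic interval of length $2^{-m}$. For $y\in J\cap2^{-m-b}\mathbb Z$ and $t\in[1,2]\cap B^{-1}\mathbb Z$, consider the step function
$$v\mapsto f_{m+b}\big(y+t2^{-m}\lfloor Bv\rfloor/B\big).$$
By (7) and (8), its $L^r[0,1]$ norm is $\lesssim f_m(y)$.

Apply (A) to each of these $B(B+1)$ functions, after normalizing. Let $\Theta_J\subset\mathcal T_m$ be the union of the exceptional families, so that $|\Theta_J|\le2B^4$. By (7), for all $y\in J$, all $t\in[1,2]$ and all $\theta\in\mathcal T_m\setminus\Theta_J$,
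$$\int f_{m+b}\big(y+t(u-u_\theta)\big)\,d\mu_\theta(u)\lesssim n^2f_m(y).\tag{10}$$
Define
$$U_\theta=\bigcup_{J:\ \theta\in\Theta_J}\big(J+[0,2^{1-m}]\big).$$
Each $U_\theta$ is a union of dyadic intervals of length $2^{-m}$, and
$$\sum_{\theta\in\mathcal T_m}\mathbf 1_{U_\theta}\le6B^4.\tag{11}$$

Given $x$, $t\in[1,2]$ and $\theta$, let $J$ be the interval containing $y=x+tu_\theta$. Either (10) applies, or $x+tu\in U_\theta$ for all $u\in\theta$. Averaging over $\theta$ and using (7), we get
$$A_tf_{m+b}(x)\lesssim n^2A_tf_m(x)+\int\big(f_{m+b}\mathbf 1_{U_{\theta(u)}}\big)(x+tu)\,d\mu(u).\tag{12}$$

**Step 2: decomposing the remainder.** For $a\in\{2,4,\dots,2^n\}$, let $F_a$ be the union of the dyadic intervals of length $2^{-m-b}$ on which the supremum of $f_{m+b}$ lies in $(a/2,a]$. Since $f_{m+b}\le2^n$, and by (7),
$$f_{m+b}\le1+\sum_aa\mathbf 1_{F_a},\qquad a\mathbf 1_{F_a}\lesssim f_{m+b},\qquad|F_a|\lesssim a^{-r}.\tag{13}$$
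Fix $a$, and put
$$g_\theta=a\mathbf 1_{F_a\cap U_\theta},\qquad w_\theta=g_\theta*\phi_{m-b}.$$
By (8) and (13), $w_\theta\lesssim f_{m-b}$.

Fix a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]$ and with spectrum in $[-1,1]$. The set $F_a\cap U_\theta$ is a union of intervals of length $2^{-m-b}$, so
$$g_\theta\le g_\theta*\big[2^{m+b}\chi(2^{m+b}\,\cdot)\big].$$
Write the kernel in brackets as $K_*+\sum_jK_j$, where
$$\widehat{K_*}(\xi)=\hat\chi(2^{-m-b}\xi)\,\eta(2^{-m}\xi),$$
$$\widehat{K_j}(\xi)=\hat\chi(2^{-m-b}\xi)\,\big(1-\eta(2^{-m}\xi)\big)\,\gamma(2^{b-m}\xi-j).$$
Only indices with $B\le|j|\le B^2+1$ occur. The first multiplier is a smooth bump at scale $2^m$. The others are smooth bumps at scale $2^{m-b}$, uniformly in $j$. Thus $|K_*|\lesssim\phi_m$ and $|K_j|\lesssim\phi_{m-b}$, which gives
$$|g_\theta*K_*|\lesssim f_m,\qquad|g_\theta*K_j|\lesssim w_\theta.\tag{14}$$

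For each $j$, the functions $h_\theta=g_\theta*K_j$ and $w_\theta$ satisfy the hypotheses of §4 with $\xi_0=j2^{m-b}$. Indeed, $|\xi_0|\ge2^m$ and $\sigma\ge2^{m-b}$. Call the resulting functions $H^j$ and $W$, and define
$$Q_{a,j}=\left(\frac{|H^j|^{2r}}{W^{r-1}}\right)^{1/(r+1)}.$$
If $|H^j|>B^{-2}W$, then $Q_{a,j}\ge B^{-2}|H^j|$. So in all cases $|H^j|\le B^{-2}W+B^2Q_{a,j}$. There are $O(B^2)$ indices $j$, and $W(x,t)\lesssim A_tf_{m-b}(x)$. Therefore
$$\int g_{\theta(u)}(x+tu)\,d\mu(u)\lesssim A_tf_m(x)+A_tf_{m-b}(x)+B^2\sum_jQ_{a,j}(x,t).\tag{15}$$

**Step 3: estimating $Q_{a,j}$.** Apply Proposition 5 with $p=r$. By (14) we have $|H^j_\theta|\lesssim W_\theta$. By Minkowski's inequality, $\|W_\theta(\cdot,t)\|_{r+1}\le\|g_\theta\|_{r+1}$ for every $t$. Also $\int\rho\le3$. Using (11), (13) and (1), we obtain
$$\begin{aligned}\int_1^2\!\!\int_{\mathbb R}Q_{a,j}^{r+1}\,dx\,dt&\lessapprox2^{-m}T_m^{-1}\sum_\theta\|g_\theta\|_{r+1}^{r+1}\\&\lessapprox2^{-m}T_m^{-1}a^{r+1}|F_a|\ \lesssim\ 2^{-m}\,\frac a{2^{m/r}}.\end{aligned}\tag{16}$$

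We also need a pointwise bound. Every interval of length $2^{-l}$ has $\mu$-measure at most $2/T_l$. Hence $\int\phi_l(y+tu)\,d\mu(u)\lesssim2^l/T_l$ for all $y\in\mathbb R$ and $t\in[1,2]$. Take $l=m-b$. For $t\in[1,2]$, (14), (13) and (1) give
$$Q_{a,j}\lesssim W\lesssim a|F_a|\,\frac{2^{m-b}}{T_{m-b}}\lesssim a^{1-r}2^{m(1-1/r)}=\Big(\frac{2^{m/r}}a\Big)^{r-1}.\tag{17}$$
Since $\bar r=r+1+\frac1{r-1}$, the bounds (16) and (17) combine to give
$$\int_1^2\!\!\int_{\mathbb R}Q_{a,j}^{\bar r}\,dx\,dt\lessapprox2^{-m}.$$
There are $O(nB^2)$ pairs $(a,j)$, so the same estimate holds for $Q=B^2\sum_{a,j}Q_{a,j}$.

**Step 4: the supremum in $t$.** By (12), (13) and (15), for all $t\in[1,2]$,
$$A_tf_{m+b}(x)\lesssim n^2Mf_m(x)+nMf_{m-b}(x)+1+Q(x,t).$$
By (7), for each $x$ we have $A_tf_{m+b}(x)\approx Mf_{m+b}(x)$ for all $t$ in some subinterval of $[1,2]$ of length $2^{-m-b}$. Averaging over that subinterval gives
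$$Mf_{m+b}(x)\lesssim n^2Mf_m(x)+nMf_{m-b}(x)+1+\Big(2^{m+b}\int_1^2Q(x,t)^{\bar r}\,dt\Big)^{1/\bar r}.$$
Take $L^{\bar r}(I)$ norms and use Step 3. This proves (9). ∎

**Corollary 7.** *We have $\|MP_n\|_{L^p\to L^q}\lessapprox1$, uniformly for $(1/p,1/q)\in\Delta(\beta)$.*

*Proof.* We have $|P_nf|\lesssim|f|*\phi_n\le f_n$. On $I=[k,k+1]$, the function $Mf_n$ depends only on the values of $f_n$ on $I^*=[k+1,k+5]$. By (7), $f_n\lesssim(f_n\mathbf 1_{I^*})_n$ on $I^*$. Proposition 6, applied to $f_n\mathbf 1_{I^*}$, therefore gives
$$\|MP_nf\|_{L^q(I)}\lessapprox\|f_n\|_{L^r(I^*)}\qquad(r\le q\le\bar r).$$
Sum the $q$-th powers over $k\in\mathbb Z$. This proves the bound at the vertices $(\beta,\beta)$ and $(\beta,\beta(1-\beta))$. The bound at $(0,0)$ is trivial. Finally, apply the Riesz–Thorin theorem to the linear operators $f\mapsto A_{t(x)}P_nf(x)$, where $t(\cdot)$ is any measurable function with values in $[1,2]$. ∎

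## 6. A power gain at one exponent

**Proposition 8.** *There is $c>0$ such that $\|MP_n\|_{L^d\to L^d}\lesssim2^{-cn}$.*

*Proof.* Split $P_nf$ into $O(B)$ pieces using the multipliers $\gamma(2^{b+2-n}\xi-j)$. Each piece $h$ satisfies $\|h\|_d\lesssim\|f\|_d$. Its spectrum lies in $\{2^{n-1}\le|\xi|\le2^{n+1}\}$. It also lies within $|\xi_0|/B$ of a point $\xi_0$ with $2^{n-2}\le|\xi_0|\le2^{n+2}$.

We use §4 with $m=m_*$, $h_\theta=h$, $w_\theta=1$ and $p=d/2$. Here $\rho(t)\approx(1+R\operatorname{dist}(t,[1,2]))^{-2}$.

The function $t\mapsto A_th(x)$ is bounded and has spectrum in $[-2^{n+2},2^{n+2}]$. Reproducing it with a Schwartz kernel at scale $2^{-n}$ gives $Mh(x)^d\lesssim2^n\int|A_th(x)|^d\rho(t)\,dt$. By Proposition 5,
$$\|Mh\|_d^d\lessapprox R\int\operatorname*{avg}_{\theta\in\mathcal T_{m_*}}\Big\|\int h(\cdot+tu)\,d\mu_\theta(u)\Big\|_d^d\,\rho(t)\,dt.$$
For $t\in[1/2,4]$, the function $y\mapsto h(t2^{-m_*}y)$ has spectrum in $\{R/4\le|\xi|\le8R\}$. By rescaling and (C), the average in the integrand is then $\lesssim R^{-2}\|h\|_d^d$. For all other $t$ it is at most $\|h\|_d^d$, and $\rho$ has integral $\lesssim R^{-2}$ over those $t$.

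Hence $\|Mh\|_d^d\lessapprox R^{-1}\|f\|_d^d$. Sum over the pieces and recall that $R\ge2^{\delta n}$. ∎

## 7. Proofs of the theorems

### 7.1. The single-scale operator

Let $z=(x,y)=(1/p,1/q)\in\Delta(\alpha)$. The case $z=0$ is trivial, so assume $x>0$. If $\kappa=0$, assume also that $x<\alpha$ and $y>(1-\alpha)x$.

Put $z_0=(1/d,1/d)$. For small $\vartheta>0$, define $z'=(x',y')$ by
$$z=(1-\vartheta)z'+\vartheta z_0.$$
Then $z'=z+O(\vartheta)$. Also $y'\le x'$, because $z_0$ lies on the diagonal.

If $\kappa=0$, then $z'\in\Delta(\beta)=\Delta(\alpha)$ for a fixed small $\vartheta$. If $\kappa=1$, the excess branching provides the margins
$$\beta-x\ge\tfrac12n^{-1/4},\qquad y-(1-\beta)x\ge\tfrac x2n^{-1/4}.$$
So in this case $z'\in\Delta(\beta)$ for $\vartheta=c_zn^{-1/4}$, with $c_z>0$ small.

Linearize as before, and interpolate Corollary 7 at $z'$ with Proposition 8 at $z_0$. In both cases,
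$$\|MP_n\|_{L^p\to L^q}\lesssim2^{C\sqrt n\log n-c\vartheta n}\lesssim2^{-c'n^{3/4}}\tag{18}$$
for all large $n$, with constants depending on $z$.

The remaining low frequencies of $f$ contribute at most a constant multiple of $|f|*\phi_0$ to $Mf$. Convolution with $\phi_0$ is bounded from $L^p$ to $L^q$. Summing (18) proves all the asserted bounds for $M$.

### 7.2. All dilations

We use a standard bootstrapping argument that goes back to [7] and to Christ; compare [6, §7].

Let $p<\infty$ be in the asserted range, and put $\varepsilon_n=\|MP_n\|_{L^p\to L^p}$. By (18), $\varepsilon_n\lesssim2^{-c'n^{3/4}}$ for $n\ge1$. Define $M^kf=\sup_{2^{-k}\le t\le2^{1-k}}|A_tf|$. Let $\mathfrak B$ be the $L^p$ operator norm of $\max_{|k|\le K}M^k$. It is finite by §7.1, and we must bound it independently of $K$.

Let $M_{HL}$ be the Hardy–Littlewood maximal operator. Then
$$M^kf\lesssim M_{HL}f+\sum_{n\ge1}M^kP_{n+k}f.$$
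By scaling, $M^kP_{n+k}$ has norm $\varepsilon_n$ on $L^p$. Write $P_j=P_j\tilde P_j$, where $\tilde P_j=P_{j-1}+P_j+P_{j+1}$.

Suppose first that $p\ge2$. Bound the maximum over $k$ by the $\ell^p$ norm, and use $\sum_j\|\tilde P_jf\|_p^p\lesssim\|f\|_p^p$. This gives $\mathfrak B\lesssim1+\sum_n\varepsilon_n$.

Now suppose that $p<2$, and consider the map $(g_k)_{|k|\le K}\mapsto(M^kP_{n+k}g_k)_{|k|\le K}$. On $L^p(\ell^p)$ its norm is at most $\varepsilon_n$. On $L^p(\ell^\infty)$ its norm is $\lesssim\mathfrak B$, because $|P_{n+k}g_k|\lesssim M_{HL}(\max_j|g_j|)$. By linearization and interpolation, its norm on $L^p(\ell^2)$ is $\lesssim\varepsilon_n^{p/2}\mathfrak B^{1-p/2}$. Take $g_k=\tilde P_{n+k}f$ and use the Littlewood–Paley inequality. We get
$$\mathfrak B\lesssim1+\mathfrak B^{1-p/2}\sum_n\varepsilon_n^{p/2}.$$

In both cases $\mathfrak B\lesssim1$. Letting $K\to\infty$ shows that $\mathcal M$ is bounded on $L^p$.

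### 7.3. Necessity

Let $\mu$ be any probability measure on $[1,2]$ whose support has Hausdorff dimension $\alpha$. Suppose that $M:L^p\to L^q$ is bounded. Testing on sums of widely separated bumps gives $q\ge p$.

Fix $s>\alpha$. Cover the support by arbitrarily short dyadic intervals with $\sum|I|^s\le1$, and sort these intervals by length. For arbitrarily large $n$ we obtain a family of at most $2^{sn}$ intervals of length $2^{-n}$ with total mass $\gtrsim n^{-2}$.

Let $f$ be the indicator of the $2^{1-n}$-neighbourhood of their union. Then $Mf\gtrsim n^{-2}$ on $[0,2^{-n}]$, so $n^{-2}2^{-n/q}\lesssim2^{-(1-s)n/p}$. Hence $1/q\ge(1-s)/p$.

Next we argue as in [9, Lemma 1.2]. One interval of the family, with left endpoint $u_0$ say, has mass $\gtrsim n^{-2}2^{-sn}$. For $f=\mathbf 1_{[-2^{1-n},2^{1-n}]}$ we get $Mf\gtrsim n^{-2}2^{-sn}$ on $[-2u_0,-u_0]$. Hence $1/p\le s$.

Letting $s\downarrow\alpha$ shows that $(1/p,1/q)\in\Delta(\alpha)$. Since $M\le\mathcal M$, this completes the proof of Theorem 1.

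Finally, suppose that $\mu$ is Ahlfors $\alpha$-regular. Put
$$f=\sum_{k\ge1}k^{-1}2^{\alpha k}\,\mathbf 1_{(-2^{-k},2^{-k})}.$$
For $|y|<1/2$ we have $f(y)\lesssim|y|^{-\alpha}/\log(1/|y|)$. Since $1/\alpha>1$, it follows that $f\in L^{1/\alpha}$. But for $u_0\in\operatorname{supp}\mu$ and every $t\in[1,2]$,
$$A_tf(-tu_0)\gtrsim\sum_kk^{-1}=\infty.$$
So $Mf=\infty$ on an interval, and no estimate holds at $p=1/\alpha$. This completes the proof of Theorem 2. ∎
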